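\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\nor}{\mathbf{nor}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}

\begin{document}

\title{On sets of non-$\sigma$-finite Hausdorff measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a problem of C.~A.~Rogers: for every continuous gauge and in every metric space, an analytic set of non-$\sigma$-finite Hausdorff measure contains continuum many pairwise disjoint compact sets of non-$\sigma$-finite measure. The sets come from random partitions, of the kind that Golshani and Shelah used to construct slow minimal reals.
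\end{abstract}

\maketitle

\section{Introduction}

Hausdorff measures are seldom $\sigma$-finite, and a classical part of their theory asks which subsets a set of infinite measure must have. The book \cite{rogers-book} gives an account of this subject and of its history.

By a \emph{gauge} we mean a continuous non-decreasing function $h:[0,\infty)\to[0,\infty)$ which vanishes at $0$ and nowhere else. The associated Hausdorff measure is denoted by $\HH^h$. A set is \emph{$\sigma$-finite} if it is a countable union of sets of finite $\HH^h$-measure.

A set which contains uncountably many disjoint Borel sets of positive measure cannot be $\sigma$-finite. A problem going back to Rogers (see \cite{rogers}, \cite{rogers-book} and the problem list \cite{mauldin}) asks for a strong converse:
\begin{quote}
\emph{If a complete separable metric space is not $\sigma$-finite for $\HH^h$, must it contain $2^{\aleph_0}$ pairwise disjoint compact sets, none of which is $\sigma$-finite?}
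\end{quote}
Davies \cite{davies68} proved this for subsets of Euclidean space. The classical methods need a regularity assumption, under which sets of infinite measure have subsets of finite positive measure. Such subsets exist in Euclidean spaces \cite{besicovitch}, in finite-dimensional compact metric spaces \cite{larman}, and for doubling gauges \cite{howroyd}. They do not exist in general: Davies and Rogers \cite{davies-rogers} found a compact metric space of infinite measure whose Borel subsets all have measure $0$ or $\infty$ (see \cite{goto} for recent work on this example). As far as we know, the problem has remained open even for compact spaces, and even if one asks only for uncountably many disjoint sets of positive measure. We give a positive answer, with no further assumption on the space or the gauge.

\begin{theorem}\label{main}
Let $h$ be a gauge, and let $A$ be an analytic subset of a metric space which is not $\sigma$-finite for $\HH^h$. Then there are a compact set $K\subseteq A$ and a continuous map $\pi:K\to2^\omega$ such that no fibre $\pi^{-1}(x)$, $x\in 2^\omega$, is $\sigma$-finite for $\HH^h$.
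\end{theorem}

\begin{corollary}\label{cor}
For every gauge $h$ and every analytic subset $A$ of a metric space, the following are equivalent:
\begin{enumerate}
\item[(a)] $A$ is $\sigma$-finite for $\HH^h$;
\item[(b)] some finite Borel measure on $A$ has the same Borel null sets as $\HH^h$;
\item[(c)] every family of pairwise disjoint compact subsets of $A$ of positive $\HH^h$-measure is countable.
\end{enumerate}
Moreover, $\HH^h(A)=\sup\{\HH^h(K):K\subseteq A\text{ is compact}\}$, whether or not these conditions hold.
\end{corollary}

So the sets which are thin in the sense of Dellacherie \cite{dellacherie} are just the $\sigma$-finite ones. Also, no Hausdorff measure on a compact space has the same null sets as Talagrand's solution to Maharam's problem \cite{talagrand08}.

The main idea is taken from Golshani and Shelah \cite{golshani-shelah}. Their global minimality condition asks for a single partition $S=S_0\cup S_1$ of a finite set such that each of many nodes of a tree can be steered into either part, with little loss of norm. They choose the partition at random and show that each node fails with very small probability. A fusion argument then reads a real one bit at a time.

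In our setting $S$ is a finite family of tiny pieces of the space. The nodes become the finitely many ways, up to a small error, in which a cover can use sets of large diameter. The bits that are read are those of $\pi$. There may be no finite measure to count with, so the binomial estimate of \cite{golshani-shelah} is replaced by an estimate which needs only subadditivity.

In Section \ref{norms} we attach a norm to each set. Section \ref{fusion} isolates two conditions on this norm, called the continuity condition and the global splitting condition, and derives Theorem \ref{main} from them. In Section \ref{random} we use random partitions to reduce both conditions to a statement about limits of covers, and in Section \ref{verify} we prove that statement. No forcing is used, and the proofs do not depend on the results quoted above.

\section{Gauges and norms}\label{norms}

Fix a gauge $h$ and a metric space $(X,d)$. We put $\diam\emptyset=0$, and all covers are countable.

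\begin{definition}
\begin{enumerate}
\item[(a)] For $E\subseteq X$ and $\delta>0$,
\[
\HH_\delta(E)=\inf\Big\{\sum_i h(\diam U_i): E\subseteq\bigcup_iU_i,\ \diam U_i\le\delta\Big\},
\]
and $\HH(E)=\HH^h(E)=\sup_{\delta>0}\HH_\delta(E)$.
\item[(b)] $\II$ is the $\sigma$-ideal of subsets of $X$ which are $\sigma$-finite for $\HH$.
\item[(c)] A non-empty set is \emph{analytic} if it is a continuous image of $\omega^\omega$.
\item[(d)] Sets $B,C$ are \emph{separated} if there is $\varepsilon>0$ with $d(x,y)\geq\varepsilon$ for all $x\in B$ and $y\in C$.
\end{enumerate}
\end{definition}

Recall that $\HH$ is a regular outer measure for which all Borel sets are measurable \cite{rogers-book}. Hence $\HH$ is continuous along increasing sequences of arbitrary sets, and $B\mapsto\HH(B\cap Y)$ is a Borel measure for every $Y\subseteq X$.

The measure of a set does not change if we pass to a subspace containing it, or if we replace $d$ by $\min\{d,1\}$. Since analytic sets are separable, we assume from now on that
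\begin{center}
$X$ is separable and $\diam X\le1$.
\end{center}

Our norm is Hausdorff content, computed modulo $\sigma$-finite sets.

\begin{definition}
For a gauge $g$, a number $0<\delta\le1$ and $E\subseteq X$, let
\[
\nor_g^\delta(E)=\inf\Big\{\sum_i g(\diam U_i): E\setminus\bigcup_iU_i\in\II,\ \diam U_i\le\delta\Big\}.
\]
We omit $g$ when $g=h$, and we omit $\delta$ when $\delta=1$. The ideal $\II$ always refers to $h$.
\end{definition}

Each $\nor^\delta_g$ is monotone and countably subadditive, and is unaffected by adding or removing a set in $\II$. If $\diam U\le\delta$, then $\nor^\delta_g(U)\le g(\diam U)$. In particular $\nor_g$ takes finite values.

\begin{lemma}\label{basic}
Let $E\subseteq X$.
\begin{enumerate}
\item[(a)] If $E\notin\II$, then $\nor(E)>0$.
\item[(b)] If $\nor(O)>c$ for every open $O\supseteq E$, then $\HH(E)\ge c$.
\item[(c)] If $E$ contains uncountably many pairwise disjoint Borel sets of positive measure, then $E\notin\II$.
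\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose $\nor(E)=0$. Then there is one $Z\in\II$ such that $E\setminus Z$ has covers with $\sum_ih(\diam U_i)$ arbitrarily small. As $h$ is non-decreasing and positive on $(0,\infty)$, the mesh of these covers tends to $0$. So $\HH(E\setminus Z)=0$ and $E\in\II$.

(b) If $\HH(E)<c$, then $E$ has a cover with $\sum_ih(\diam U_i)<c$. By the continuity of $h$ we may take the $U_i$ open, and then their union has norm less than $c$.

(c) Suppose $E=\bigcup_nY_n$ with $\HH(Y_n)<\infty$. Each of the given Borel sets has positive measure for one of the finite measures $B\mapsto\HH(B\cap Y_n)$. For each $n$ this can happen for only countably many disjoint sets.
\end{proof}

\section{Disjoint compact sets from splitting}\label{fusion}

The following theorem reduces the problem to two properties of the norm. Its proof is Choquet's capacitability argument, carried out along a binary tree.

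\begin{theorem}\label{abstract}
Suppose that $\nor$ has the following properties.
\begin{enumerate}
\item[(a)] (the continuity condition) If $E_0\subseteq E_1\subseteq\cdots\subseteq X$, then
\[
\nor\Big(\bigcup_nE_n\Big)=\sup_n\nor(E_n).
\]
\item[(b)] (the global splitting condition) If $E\subseteq X$ and $\nor(E)>c>0$, then there are disjoint closed sets $C_0,C_1\subseteq X$ with $\nor(E\cap C_l)>c$ for both $l<2$.
\end{enumerate}
Then the conclusion of Theorem \ref{main} holds for every analytic $A\subseteq X$ with $A\notin\II$.
\end{theorem}

\begin{proof}
Let $\Phi:\omega^\omega\to A$ be a continuous surjection. By Lemma \ref{basic}(a), we can fix $c$ with $0<c<\nor(A)$.

\begin{claim}\label{scheme}
There are closed sets $F_s\subseteq\omega^\omega$, for $s\in2^{<\omega}$, such that:
\begin{enumerate}
\item[$(\alpha)$] $\nor(\Phi[F_s])>c$;
\item[$(\beta)$] $F_{s^\frown0},F_{s^\frown1}\subseteq F_s$, and $\Phi[F_{s^\frown0}]\cap\Phi[F_{s^\frown1}]=\emptyset$;
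\item[$(\gamma)$] if $s\in 2^n$ and $l<2$, then $\{y(n):y\in F_{s^\frown l}\}$ is finite.
\end{enumerate}
\end{claim}

\begin{proof}
Let $F_\emptyset=\omega^\omega$. Given $F_s$ with $s\in2^n$, apply (b) to $\Phi[F_s]$ to get $C_0$ and $C_1$. For $l<2$ and $b<\omega$ put
\[
F_{l,b}=\{y\in F_s:\Phi(y)\in C_l\text{ and }y(n)\le b\}.
\]
These sets are closed, and $\Phi[F_s]\cap C_l$ is the increasing union of the sets $\Phi[F_{l,b}]$, $b<\omega$. By (a), there is $b$ with $\nor(\Phi[F_{l,b}])>c$. Let $F_{s^\frown l}=F_{l,b}$.
\end{proof}

The set $F=\bigcap_n\bigcup_{s\in2^n}F_s$ is closed, and each coordinate is bounded on it. So $F$ and $K=\Phi[F]$ are compact. For every $n$, the sets $K_s=\Phi[F\cap F_s]$, $s\in2^n$, form a partition of $K$ into compact sets, and these partitions refine one another. Hence there is a continuous $\pi_0:K\to2^\omega$ with
\[
\pi_0^{-1}(x)=\bigcap_nK_{x\restriction n}\qquad\text{for all }x\in2^\omega.
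\]

\begin{claim}\label{fibres}
$\HH(\pi_0^{-1}(x))\ge c$ for every $x\in2^\omega$.
\end{claim}

\begin{proof}
Let $O\supseteq\pi_0^{-1}(x)$ be open. By $(\alpha)$ and Lemma \ref{basic}(b), it is enough to find $n$ with $\Phi[F_{x\restriction n}]\subseteq O$. If there is none, pick $y_n\in F_{x\restriction n}\setminus\Phi^{-1}[O]$ for each $n$. By $(\beta)$ and $(\gamma)$, the sequence $\langle y_n:n<\omega\rangle$ is bounded in each coordinate, so it has a convergent subsequence. The limit $y$ lies in every $F_{x\restriction n}$, and $\Phi(y)\notin O$. But then $y\in F$ and $\Phi(y)\in\pi_0^{-1}(x)\subseteq O$, a contradiction.
\end{proof}

Define $\pi(z)=\langle\pi_0(z)(2n):n<\omega\rangle$. This map is continuous, and each of its fibres contains continuum many fibres of $\pi_0$. By Claim \ref{fibres} and Lemma \ref{basic}(c), no fibre of $\pi$ belongs to $\II$.
\end{proof}

\section{Sufficient conditions for the global splitting condition}\label{random}

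For a finite set $S$ and $\FF\subseteq\mathcal P(S)$, write $\Prob(\FF)=2^{-|S|}|\FF|$. Thus we choose a partition $S=S_0\cup S_1$ uniformly at random, and each of $S_0,S_1$ is a uniformly random subset of $S$.

The next two lemmas are of a known type. The first is a variant of Frankl's bound for $3$-wise intersecting families \cite{frankl}. Estimates like the second also follow from Talagrand's inequality on control by several points; see \cite{talagrand95} and \cite{schechtman}. We include the short proofs.

\begin{lemma}\label{three}
Let $S$ be finite, let $m$ be an integer, and let $\FF_1,\FF_2,\FF_3\subseteq\mathcal P(S)$ be closed under subsets. Suppose that $|S\setminus(T_1\cup T_2\cup T_3)|\ge m$ whenever $T_j\in\FF_j$ for $j=1,2,3$. Then
\[
\Prob(\FF_1)\Prob(\FF_2)\Prob(\FF_3)\le4^{-m}.
\]
\end{lemma}

\begin{proof}
We argue by induction on $|S|$. The case $m\le0$ is trivial. If $S=\emptyset$ and $m>0$, then one of the families is empty.

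Otherwise fix $s\in S$, and consider the following families of subsets of $S\setminus\{s\}$:
\[
\FF_j^0=\{T\in\FF_j:s\notin T\},\qquad\FF_j^1=\{T\setminus\{s\}:s\in T\in\FF_j\}.
\]
Both are closed under subsets, and $\FF_j^1\subseteq\FF_j^0$. Let $p_j\ge q_j$ be their probabilities in $\mathcal P(S\setminus\{s\})$, so that $\Prob(\FF_j)=(p_j+q_j)/2$. We may assume that every $p_j$ is positive. Put $u=4^mp_1p_2p_3$.

The induction hypothesis for $\FF_1^0,\FF_2^0,\FF_3^0$ and $m-1$ gives $u\le4$. If one family $\FF_j^0$ is replaced by $\FF_j^1$, then the hypothesis applies with $m$, and gives $uq_j/p_j\le1$. Now
\[
4^m\prod_{j=1}^3\Prob(\FF_j)=u\prod_{j=1}^3\frac{1+q_j/p_j}2.
\]
If $u\le1$, the right side is at most $1$. If $1<u\le4$, it is at most $(u+1)^3/(8u^2)$. This is again at most $1$, because
\[
(u+1)^3-8u^2=(u-1)(u^2-4u-1)\le0.\qedhere
\]
\end{proof}

\begin{lemma}\label{tail}
Let $S$ be finite, and let $\varphi:\mathcal P(S)\to[0,\infty)$ be monotone and subadditive, with $\varphi(\emptyset)=0$. Suppose that $a>0$ and $\varphi(\{s\})\le a$ for all $s\in S$. If $t\ge0$, $k<\omega$ and $\varphi(S)>3t+3ka$, then
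\[
\Prob(\{T\subseteq S:\varphi(T)\le t\})\le4^{-k}.
\]
\end{lemma}

\begin{proof}
The family $\FF=\{T:\varphi(T)\le t\}$ is closed under subsets. For $T_1,T_2,T_3\in\FF$ we have
\[
\varphi(S)\le3t+a\,|S\setminus(T_1\cup T_2\cup T_3)|,
\]
so these three sets omit at least $3k$ points. By Lemma \ref{three}, $\Prob(\FF)^3\le4^{-3k}$.
\end{proof}

Passing to a random half may therefore cost a factor of $3$, whereas the global splitting condition allows no loss. We will show that the loss falls only on sets of small diameter, and we will pay for it in advance by making such sets three times cheaper. For this we need continuity in the gauge as well as in the set.

\begin{definition}
The \emph{limit condition} is the following statement. Let $g$ and $g_n$, $n<\omega$, be gauges lying between $h/3$ and $h$, with $g_n\to g$ uniformly on $[0,1]$. Let $E_0\subseteq E_1\subseteq\cdots\subseteq X$. If $\nor_{g_n}(E_n)\le c$ for all $n$, then $\nor_g(\bigcup_nE_n)\le c$.
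\end{definition}

\begin{lemma}\label{splitting}
The limit condition implies the continuity condition and the global splitting condition.
\end{lemma}

\begin{proof}
The continuity condition is the case $g_n=g=h$. For the global splitting condition, suppose $\nor(E)>c>0$, and choose
\[
c<c_1<c_2<c_3<\nor(E).
\]

\underline{Making small sets cheaper.} For $0<\delta<1$, let $\lambda_\delta$ equal $1/3$ on $[0,\delta]$, equal $1$ on $[2\delta,\infty)$, and be linear in between. Then $\lambda_\delta h$ is a gauge between $h/3$ and $h$, and it tends to $h$ uniformly as $\delta\to0$. Apply the limit condition with all $E_n=E$. It follows that we can fix $\delta$ such that the gauge $g=\lambda_\delta h$ satisfies $\nor_g(E)>c_3$. Since $g\le h$, and $g=h/3$ on $[0,\delta]$,
\begin{equation}\label{cheap}
\nor_g(B)\le\nor(P)+\tfrac13\nor^\delta(B\setminus P)\qquad\text{for all }B,P\subseteq X.
\end{equation}

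For every $\varepsilon>0$, the space $X$ can be partitioned into countably many $F_\sigma$ sets of diameter at most $\varepsilon$: cover it by countably many small open balls, and remove from each ball the earlier ones. So the limit condition, with all $g_n=g$, yields the following.
\begin{enumerate}
\item[$(*)$] If $\nor_g(B)>c_3$ and $\varepsilon>0$, then there is a finite family $\DD$ of pairwise disjoint $F_\sigma$ sets of diameter at most $\varepsilon$ with $\nor_g(B\cap\bigcup\DD)>c_3$.
\end{enumerate}

\underline{The tests.} As $h$ is uniformly continuous on bounded intervals and $h(\delta)>0$, there is $\eta>0$ such that
\begin{equation}\label{enlarge}
h(t+2\eta)\le\frac{c_2}{c_1}\,h(t)\qquad\text{for }\delta\le t\le1.
\end{equation}
Let $\DD$ be given by $(*)$ for $B=E$ and $\varepsilon=\eta$, and put $E'=E\cap\bigcup\DD$. Call $P$ a \emph{test} if it is the union of a subfamily of $\DD$ and $\nor(P)\le c_2$. There are at most $2^{|\DD|}$ tests.

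\underline{The random partition.} Choose $k$ with $2^{|\DD|+1}4^{-k}<1$, and then $0<\zeta\le\delta$ with $k\,h(\zeta)<c_3-c_2$. Let $S$ be the finite family given by $(*)$ for $B=E'$ and $\varepsilon=\zeta$. For a test $P$ and $T\subseteq S$, set
\[
\varphi_P(T)=\nor^\delta\Big(\big(E'\cap\textstyle\bigcup T\big)\setminus P\Big).
\]
This function is monotone and subadditive, and it is at most $h(\zeta)$ on singletons. By \eqref{cheap}, applied to $B=E'\cap\bigcup S$,
\[
\varphi_P(S)>3(c_3-\nor(P))>3(c_2-\nor(P))+3k\,h(\zeta).
\]
Take a random partition $S=S_0\cup S_1$. By Lemma \ref{tail}, for each test $P$ and each $l<2$, the event $\varphi_P(S_l)\le c_2-\nor(P)$ has probability at most $4^{-k}$. By the choice of $k$, these probabilities add up to less than $1$. So we can fix a partition such that
\begin{equation}\label{good}
\varphi_P(S_l)>c_2-\nor(P)\qquad\text{for every test }P\text{ and both }l<2.
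\end{equation}

\begin{claim}
For $l<2$, the set $A_l=E'\cap\bigcup S_l$ has norm at least $c_1$.
\end{claim}

\begin{proof}
Suppose that $A_l\setminus\bigcup_iU_i\in\II$ and $\sum_ih(\diam U_i)<c_1$. Call $U_i$ \emph{large} if $\diam U_i>\delta$, and let $b$ be the contribution of the large sets to this sum. Let $P$ be the union of those members of $\DD$ which meet a large set.

The members of $\DD$ which meet a given $U_i$ have a union of diameter at most $\diam U_i+2\eta$. So by \eqref{enlarge},
\[
\nor(P)\le\frac{c_2}{c_1}\,b<c_2,
\]
and $P$ is a test. Since $A_l\subseteq\bigcup\DD$, no point of $A_l\setminus P$ lies in a large set. Hence the remaining $U_i$ cover $A_l\setminus P$ up to a set in $\II$, and
\[
\varphi_P(S_l)<c_1-b\le\frac{c_2}{c_1}(c_1-b)\le c_2-\nor(P).
\]
This contradicts \eqref{good}.
\end{proof}

The sets $\bigcup S_0$ and $\bigcup S_1$ are disjoint, and each is an increasing union of closed sets. Also $\nor(E\cap\bigcup S_l)\ge c_1>c$. By the continuity condition there are closed sets $C_l\subseteq\bigcup S_l$ with $\nor(E\cap C_l)>c$.
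\end{proof}

\section{The norm satisfies the conditions of Theorem \ref{abstract}}\label{verify}

It remains to prove the limit condition. This is a form of the increasing sets lemma. Taking a limit of covers, one set at a time, is the classical way to prove such lemmas; see \cite{sion-sjerve}, \cite{davies70} and \cite{rogers-book}. The versions we know make assumptions on the space or the gauge, so we give a complete proof. For compact $X$, the argument for totally bounded sets in Claim \ref{bounded} is all that is needed.

Fix a non-principal ultrafilter $\UU$ on $\omega$. In this section $\lim_n$ is the limit along $\UU$, and ``for almost all $n$'' means for all $n$ in some member of $\UU$.

\begin{lemma}\label{covers}
Let $E$ be the union of $E_0\subseteq E_1\subseteq\cdots\subseteq X$. Let $L<\infty$, and let $\langle t_i:i<\omega\rangle$ be a non-increasing sequence of positive numbers tending to $0$. Suppose that for all $n$ and $i$,
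\[
E_n\subseteq\bigcup_{j<\omega}U_{n,j},\qquad\sum_{j<\omega}h(\diam U_{n,j})\le L,\qquad\diam U_{n,i}\le t_i.
\]
Put $d_i=\lim_n\diam U_{n,i}$. Then for any positive numbers $\eta_i$, $i<\omega$, there are sets $V_i$ with $\diam V_i\le d_i+2\eta_i$ and $E\setminus\bigcup_iV_i\in\II$.
\end{lemma}

\begin{proof}
With the convention $\dist(x,\emptyset)=1$, let $f_i(x)=\lim_n\dist(x,U_{n,i})$. Then
\begin{equation}\label{diam}
d(x,y)\le f_i(x)+d_i+f_i(y)\qquad\text{for all }x,y\in X.
\end{equation}
So $V_i=\{x:f_i(x)<\eta_i\}$ has diameter at most $d_i+2\eta_i$. Fix $m<\omega$ and put
\[
Y=E_m\setminus\bigcup_iV_i.
\]
It is enough to show that $Y\in\II$. Note that $f_i\ge\eta_i$ on $Y$.

Say that an index $i$ \emph{avoids} a set $C$ if $U_{n,i}\cap C=\emptyset$ for almost all $n$. The sets avoided by $i$ are closed under subsets and finite unions. If $f_i(y)>r$, then $i$ avoids the open ball with centre $y$ and radius $r$.

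We have $\sum_ih(d_i)\le L$, so $\tau(k)=\sum_{i\ge k}h(d_i)$ tends to $0$. For $C\subseteq X$ define
\[
\mu_k(C)=\lim_n\sum\{h(\diam U_{n,i}):i\ge k,\ U_{n,i}\cap C\ne\emptyset\},\qquad\mu(C)=\inf_k\mu_k(C).
\]
The sequence $\mu_k(C)$ is non-increasing in $k$. The function $\mu$ is monotone, finitely subadditive and bounded by $L$. It is additive on separated sets, because $t_k\to0$. Therefore
\begin{equation}\label{additive}
\sum_j\mu(C_j)\le L\qquad\text{whenever the sets }C_j\text{ are pairwise separated.}
\end{equation}
For $j>k$ we have $\mu_k(C)\le\mu_j(C)+\tau(k)$, and so $\mu_k(C)\le\mu(C)+\tau(k)$. If every $i<k$ avoids $C$, then for almost all $n$ the sets $U_{n,i}$ which have $i\ge k$ and meet $C$ cover $Y\cap C$. Thus
\begin{equation}\label{cost}
\HH_{t_k}(Y\cap C)\le\mu(C)+\tau(k)\qquad\text{if every }i<k\text{ avoids }C.
\end{equation}

We next choose a sequence of scales. Let $k_1=0$. Given $k_s$, where $s\ge1$, pick $0<\rho_s\le2^{-s}$ with $\rho_s\le\eta_i$ for all $i<k_s$. Then pick integers $k_s<k(s,1)<k(s,2)<\cdots$ such that
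\begin{equation}\label{scales}
t_{k(s,l)}\le4^{-l-1}\rho_s\quad\text{and}\quad\tau(k(s,l))\le2^{-s-l}\qquad\text{for }l\ge1,
\end{equation}
and let $k_{s+1}=k(s,1)$. Put
\[
Y_s=\{y\in Y:f_i(y)\ge\rho_s\text{ for all }i<k_{s+1}\},
\]
and let $Y^*$ be the set of points which lie in infinitely many $Y_s$.

\begin{claim}\label{bounded}
$Y\setminus Y^*\in\II$.
\end{claim}

\begin{proof}
First let $T\subseteq Y$ be totally bounded, and let $k\geq 1$. Cover $T$ by finitely many balls with centres in $T$ and radius less than $\min_{i<k}\eta_i$. Every $i<k$ avoids these balls, and hence avoids $T$. By \eqref{cost}, $\HH_{t_k}(T)\le2L$. As $k$ was arbitrary, $\HH(T)\le2L$.

If $y\in Y\setminus Y_s$, then $f_i(y)<\rho_s$ for some $i<k_{s+1}$, and $i\ge k_s$ by the choice of $\rho_s$. So by \eqref{diam}, $Y\setminus Y_s$ is covered by finitely many sets of diameter at most $2\rho_s+t_{k_s}$. This bound tends to $0$. Hence $\bigcap_{s\ge p}(Y\setminus Y_s)$ is totally bounded for every $p$. The union of these sets is $Y\setminus Y^*$.
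\end{proof}

\begin{claim}\label{cells}
For each $s\ge1$ there are sets $O_{s,l}$ and $N_{s,l}$, for $l\ge1$, such that:
\begin{enumerate}
\item[(a)] $Y_s\subseteq\bigcup_lO_{s,l}$;
\item[(b)] $\mu(N_{s,l})\le2^{-s-l}$, and $O_{s,l}\setminus N_{s,l}$ is separated from $X\setminus O_{s,l}$;
\item[(c)] every $i<k(s,l)$ avoids $O_{s,l}\setminus\bigcup_{j<l}O_{s,j}$.
\end{enumerate}
\end{claim}

\begin{proof}
If $Y_s=\emptyset$, let all the sets be empty. Otherwise write $\rho=\rho_s$ and $\varepsilon_l=t_{k(s,l)}$, and let $a_i=\inf\{f_i(y):y\in Y_s\}$. Choose non-empty finite sets $D_l\subseteq Y_s$, whose union is dense in $Y_s$, such that
\begin{equation}\label{centres}
\min_{y\in D_l}f_i(y)<a_i+\varepsilon_l\qquad\text{for all }i<k(s,l+1).
\end{equation}

Consider the open interval
\[
J_l=\big(\rho/2+4^{-l}\rho,\ \rho/2+2\cdot4^{-l}\rho\big).
\]
Disjoint closed subintervals of $J_l$ have separated preimages under the $1$-Lipschitz function $\dist(\cdot,D_l)$. So by \eqref{additive} there are $r_l'<r_l$ in $J_l$ such that
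\[
N_{s,l}=\{x:r_l'\le\dist(x,D_l)\le r_l\}
\]
satisfies $\mu(N_{s,l})\le2^{-s-l}$. Let $O_{s,l}=\{x:\dist(x,D_l)<r_l\}$. Then (b) holds, and (a) holds because every $r_l$ exceeds $\rho/2$. By \eqref{scales},
\begin{equation}\label{radii}
r_l<\rho\quad\text{and}\quad r_l-r_{l+1}>4^{-l}\rho/2\ge2\varepsilon_l.
\end{equation}

To prove (c), let $i<k(s,l)$. If $i<k(s,1)$, then $f_i\ge\rho>r_l$ on $D_l$, so $i$ avoids $O_{s,l}$. Otherwise there is $j$ with $1\leq j<l$ and $k(s,j)\le i<k(s,j+1)$. There are two cases.

\underline{Case 1. $a_i\ge r_j-2\varepsilon_j$.} By \eqref{radii}, $a_i>r_{j+1}\ge r_l$. So $f_i>r_l$ on $D_l$, and $i$ avoids $O_{s,l}$.

\underline{Case 2. $a_i<r_j-2\varepsilon_j$.} By \eqref{centres} there is $y\in D_j$ with $f_i(y)<r_j-\varepsilon_j$. Also $\diam U_{n,i}\le t_i\le\varepsilon_j$ for all $n$. Hence $U_{n,i}\subseteq O_{s,j}$ for almost all $n$, and $i$ avoids $O_{s,l}\setminus O_{s,j}$.
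\end{proof}

\begin{claim}\label{rest}
$\HH(Y^*)\le L+2$.
\end{claim}

\begin{proof}
Fix $p\ge1$. List the pairs $(s,l)$ with $s\ge p$ and $l\ge1$ in order type $\omega$, with $(s,l)$ before $(s,l+1)$. Let $C_{s,l}$ be $O_{s,l}$ minus all the sets $O_{s',l'}$ listed earlier. By Claim \ref{cells}(a), the sets $C_{s,l}$ cover $Y^*$.

By Claim \ref{cells}(b), the set $C_{s,l}\setminus N_{s,l}$ is separated from every later $C_{s',l'}$. So \eqref{additive} gives
\[
\sum_{s,l}\mu(C_{s,l})\le\sum_{s,l}\mu(C_{s,l}\setminus N_{s,l})+\sum_{s,l}\mu(N_{s,l})\le L+1.
\]
By Claim \ref{cells}(c), every $i<k(s,l)$ avoids $C_{s,l}$. Since $k(s,l)\ge k_p$, it follows from \eqref{cost} and \eqref{scales} that
\[
\HH_{t_{k_p}}(Y^*)\le\sum_{s,l}\big(\mu(C_{s,l})+\tau(k(s,l))\big)\le L+2.
\]
Now let $p\to\infty$.
\end{proof}

Claims \ref{bounded} and \ref{rest} show that $Y\in\II$.
\end{proof}

\begin{lemma}\label{limit}
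The limit condition holds.
\end{lemma}

\begin{proof}
Let $g_n$, $g$, $E_n$ and $c$ be as in the limit condition, and let $E=\bigcup_nE_n$. Choose sets $U_{n,i}$ with
\[
E_n\setminus\bigcup_iU_{n,i}\in\II\quad\text{and}\quad\sum_ig_n(\diam U_{n,i})\le c+2^{-n}.
\]
Countable sets belong to $\II$, so we may discard the sets of diameter $0$. For each $n$, we can then arrange the others in order of non-increasing diameter, adding empty sets if there are only finitely many. After removing one set in $\II$ from $E$ and from all the $E_n$, we may also assume that $E_n\subseteq\bigcup_iU_{n,i}$.

Since $h\le3g_n$, we have $\sum_ih(\diam U_{n,i})\le L$, where $L=3(c+1)$. Hence $h(\diam U_{n,i})\le L/(i+1)$. So Lemma \ref{covers} applies, with
\[
t_i=\max\{t\in[0,1]:h(t)\le L/(i+1)\}.
\]
By uniform convergence, $\lim_ng_n(\diam U_{n,i})=g(d_i)$ for each $i$. Taking limits of finite partial sums, we get $\sum_ig(d_i)\le c$. Given $\varepsilon>0$, choose $\eta_i>0$ with $\sum_ig(d_i+2\eta_i)\le c+\varepsilon$. The sets $V_i$ of Lemma \ref{covers} then show that $\nor_g(E)\le c+\varepsilon$.
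\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{limit} and \ref{splitting}, the norm satisfies both conditions of Theorem \ref{abstract}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose (a) holds. Write $A$ as an increasing union of sets $Y_n$ of finite measure, and let $\nu_n(B)=\HH(B\cap Y_n)$ for Borel $B\subseteq A$. Then $\sum_n2^{-n}\nu_n/(1+\HH(Y_n))$ witnesses (b). Clearly (b) implies (c), and (c) implies (a) by Theorem \ref{main}.

If $A$ is not $\sigma$-finite, the last assertion follows from Theorem \ref{main}. If it is, we use the standard fact that a finite Borel measure on an analytic metric space is inner regular with respect to compact sets. This gives $\sup_K\HH(K)\ge\sup_K\nu_n(K)=\HH(Y_n)$ for every $n$, and $\HH(Y_n)\to\HH(A)$.
\end{proof}

\begin{remark}
Hausdorff measures are also defined for functions $h$ which are only right-continuous. Theorem \ref{main} fails for these, already for a $G_\delta$ subset of a compact space.

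Define $N_k$, $a_k$ and $n_k$ by recursion. Let $N_k$ be the least number of sets of diameter at most $2^{-k-1}$ needed to cover $\prod_{j<k}[0,2^{-j}]^{n_j}$ in the supremum metric, with $N_0=1$. Let $a_k=2^{-k}/N_k$, and choose $n_k\geq1$ with $2^{n_k}\ge1/a_k$. Put $h=a_k$ on $[2^{-k-1},2^{-k})$, $h=1$ on $[1,\infty)$ and $h(0)=0$. Give
\[
A=\prod_{k<\omega}(0,2^{-k})^{n_k}
\]
the supremum metric.

If $K\subseteq A$ is compact, then its $k$-th projection has diameter less than $2^{-k}$. So $K$ is covered by $N_k$ sets of diameter less than $2^{-k}$, at total cost at most $2^{-k}$. Thus $\HH^h(K)=0$.

Now consider countably many subsets of $A$ of total cost less than $1$. After enlarging singletons, we may assume that all of them have positive diameter. Fewer than $2^{n_k}$ of them have diameter in $[2^{-k-1},2^{-k})$. For small $\varepsilon>0$, the $k$-th projection of each of these contains at most one point of $\{\varepsilon,2^{-k}-\varepsilon\}^{n_k}$. So some $x_k\in(0,2^{-k})^{n_k}$ lies in none of these projections, and $\langle x_k:k<\omega\rangle$ is not covered. Hence $\HH^h(A)\ge1$. The $\sigma$-finite case of the preceding proof does not use the continuity of $h$, so $A$ is not $\sigma$-finite, although all its compact subsets are null.

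We do not know whether Theorem \ref{main} extends to right-continuous $h$ when $A$ itself is compact.
\end{remark}

\end{document}
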